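\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\tR}{\widetilde{R}}

\begin{document}

\title{Eisenstein Series and Commutative $MU$-Algebra Forms of $\BP{2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
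\maketitle

\begin{abstract}
At every odd prime we construct a form of $\BP{2}$ which is an $E_\infty$-algebra over $MU$, and we determine all of its $E_\infty$ complex orientations. We follow the method of Ando--Hopkins--Rezk and Wilson, with an explicit correspondence on a weighted projective line in place of the Hecke correspondence. Our form lies in a one-parameter family of $E_\infty$-rings, no other member of which has even an $H_\infty$ complex orientation.
\end{abstract}

\tableofcontents
\newpage

\section*{Introduction}

A genus of stably complex manifolds is a ring map out of $MU_*$. When the target is torsion-free, the genus is recorded by its characteristic series
\[
\exp\Big(\sum_{k\ge1} g_k\frac{z^k}{k!}\Big),
\]
and one may ask which series come from maps of $E_\infty$-rings $MU\to X$. In the familiar cases the coefficients are arithmetic.

\begin{example}
The Todd genus has $g_k=-B_k/k$ for $k\ge2$, where $B_k$ is a Bernoulli number. It comes from an $E_\infty$-map $MU\to KU$ \cite{Joa}.
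\end{example}

\begin{example}
For Hirzebruch's elliptic genus of level $N$, the $g_k$ are Eisenstein series. It comes from an $E_\infty$-map $MU\to tmf_1(N)$ \cite{Sen22}; see also \cite{Abs}.
\end{example}

Ando, Hopkins and Rezk \cite{AHR} found the reason for this pattern, and Wilson \cite{Wil} developed their argument for topological modular forms with level structure. Rezk's logarithm turns a $K(1)$-local orientation into a $p$-adic measure whose moments are essentially the $g_k$. To pass to height two, the measure must be fixed by the Atkin operator, which makes $g_k$ a Hecke eigenform with eigenvalue $1+p^{k-1}$. In those papers the theory of modular forms supplies such a measure \cite{Kat}.

The truncated Brown--Peterson spectra come with no such supply. A \emph{form of $\BP{n}$} is a $p$-local complex oriented ring spectrum whose homotopy is the polynomial ring over $\Z_{(p)}$ on the first $n$ Hazewinkel generators. This condition does not depend on the orientation \cite[\S3]{LN}. Hahn and Wilson \cite{HW} built $E_3$-$MU$-algebra forms for all $n$ and $p$, and it is natural to ask when $E_3$ can be improved to $E_\infty$. This is possible for $n\le1$. For $n\ge3$ and $p$ odd it is not, by a theorem of Senger \cite[Theorem 1.3]{Sen17}.

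That leaves $n=2$. At the prime $2$, Lawson and Naumann \cite{LN} showed that $tmf_1(3)$ is a form of $\BP{2}$, so the second example gives an answer. We know of no earlier answer at any odd prime. Hill and Lawson \cite{HiL} obtained an $E_\infty$ form at $p=3$ from a Shimura curve, without an $E_\infty$ orientation. For $p\ge5$ the existence of an $E_\infty$ form is \cite[Question 1.5]{Sen17}, and modular curves can help at only finitely many primes \cite[\S1]{LN}.

In this paper we settle the case $n=2$ by writing down a Hecke operator by hand and producing its Eisenstein measure. Fix an odd prime $p$. Give $a$ and $b$ weight $p-1$, and embed $\Q[v_1,v_2]$ in $\Q[a,b]$ by
\[
v_1=a+b,\qquad v_2=a^pb/p^p.
\]
The larger ring is free of rank $p+1$ over the smaller. Define an operator on $\Q[v_1,v_2]$ by
\[
Tf=\frac1p\,\Tr\big(f|_{(a,b)\mapsto(b,\,p^{p-1}a)}\big).
\]
We will see that for each $k=(p-1)m>0$ there is a unique $E_k\in\Q[v_1,v_2]$ of weight $k$ with
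\[
TE_k=(1+p^{k-1})E_k,\qquad E_k\equiv v_1^m \pmod{v_2}.
\]
Write $\ell$ for the $p$-local connective Adams summand, with $\pi_*\ell=\Z_{(p)}[v_1]$.

\begin{theorem}\label{thm:main}
Let $p$ be odd. There is an $E_\infty$ form $R$ of $\BP{2}$, with $\pi_*R=\Z_{(p)}[v_1,v_2]$, and an $E_\infty$-map $\ev\colon R\to\ell$ with $v_1\mapsto v_1$ and $v_2\mapsto0$, such that the following hold.
\begin{enumerate}
\item There is an $E_\infty$-map $MU\to R$ with characteristic series
\[
\exp\Big(-\sum_{k>0,\ (p-1)\mid k}\frac{B_k}{k}\,E_k\,\frac{z^k}{k!}\Big).
\]
\item Composition with $\ev$ is a bijection
\[
\pi_0\mathrm{Map}_{E_\infty}(MU,R)\longrightarrow\pi_0\mathrm{Map}_{E_\infty}(MU,\ell).
\]
An orientation of $\ell$ with coefficients $g_k=b_kv_1^{k/(p-1)}$ lifts to one with coefficients $g_k=b_kE_k$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
At every prime, $\BP{2}$ has a form which is an $E_\infty$-$MU$-algebra. At an odd prime, $\BP{n}$ has such a form if and only if $n\le2$.
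\end{corollary}

We have to construct the ring $R$ along the way, but an $E_\infty$-structure by itself does not give an orientation.

\begin{theorem}\label{thm:family}
The ring $R$ is the member $R_1$ of a family of $E_\infty$ forms $R_\lambda$ of $\BP{2}$, indexed by $\lambda\in1+p\Z_p$. If $\lambda\ne1$, there is no $H_\infty$-map from $MU$ to $R_\lambda$ or to its $p$-completion.
\end{theorem}

\begin{remark}
Inverting $v_2$ in $R$ gives a commutative $MU$-algebra form of Johnson--Wilson theory $E(2)$. We do not classify all orientable forms of $\BP{2}$.
\end{remark}

Here is the plan. In \S1 we review the obstruction theory for orientations. We isolate one consequence of Rezk's logarithm: $K(1)$-local $E_\infty$ orientations can be pushed forward along unital maps of \emph{spectra}.

The rings $R_\lambda$ come from a fracture square
\[
\xymatrix{\tR\ar[r]\ar[d]&\hE\ar[d]\\ Y\ar[r]&L_{K(1)}\hE}
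\]
as in \cite{LN}. In \S2 we choose coordinates on the $K(2)$-local ring $\hE$ in which the total power operation is algebraic. The formula has the shape of Rezk's at $p=2$ \cite{Rez08}; a different presentation valid at all primes is given by Zhu \cite{Zhu}. In \S3 we build the $K(1)$-local ring $Y$ by attaching cells, as Hopkins did for $tmf$ \cite{Hop}.

In \S4 we show that the Atkin operator of $Y$ is topologically nilpotent on cusp forms. As in Hida's theory \cite{Hid}, a constant term then extends uniquely to an ordinary family. For $\lambda=1$ this family is a measure fixed by the Atkin operator, and its moments come from the polynomials $E_k$. In \S5 we use the measure to orient $Y$ and extend the orientation over the square. For the last step we use a theorem of Senger in place of the analysis of $gl_1$ in \cite[\S4]{Wil}. The appendix has some explicit formulae.

\section{Background on Orientations and Logarithms}

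Throughout, $p$ is an odd prime. A class in $\pi_{2k}$ is said to have \emph{weight} $k$.

\subsection{Orientations}

For an $E_\infty$-ring $X$ put $\Or(X)=\mathrm{Map}_{E_\infty}(MU,X)$. Let $bu=\tau_{\ge2}ku$, and let $Q$ be the cofiber of the $J$-homomorphism $\Sigma^{-1}bu\to gl_1S$. By \cite{ABGHR}, $\Or(X)$ is the space of extensions
\[
\xymatrix{\Sigma^{-1}bu\ar[r]&gl_1S\ar[r]\ar[d]&Q\ar@{-->}[dl]^{\alpha}\\&gl_1X}
\]
or equivalently of nullhomotopies of $\Sigma^{-1}bu\to gl_1X$.

The map $Q\to bu$ is a rational equivalence. So $\alpha$ carries a generator of $\pi_{2k}bu$ to a class $g_k(\alpha)\in\pi_{2k}X\otimes\Q$. Let $x$ be the underlying complex orientation of $\alpha$, and let $z$ be the additive orientation of $X_\Q$. With suitable signs for the generators,
\begin{equation}\label{eq:char}
x=z\exp\Big(-\sum_{k\ge1}g_k\frac{z^k}{k!}\Big);
\end{equation}
see \cite{AHR} or \cite[\S1.1]{Wil}. We use this formula to define $g_k$ for any complex orientation. If $\pi_*X$ is torsion-free, the $g_k$ determine $x$.

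The rationalization of $MU$ is free on even classes. Thus, if $X$ is rational with even homotopy, $\pi_0\Or(X)$ is the set of complex orientations and $\pi_1\Or(X)=0$.

We also need the \emph{Ando criterion} for a complex orientation $x$ of a $p$-local $E_\infty$-ring $X$ \cite[\S1.1]{Sen22}. It asks for the vanishing of a certain class, natural in $(X,x)$, which lies in a free module of rank one over
\[
X^*(BC_p\times\mathbb{CP}^\infty)/I.
\]
Here $I$ is generated by the transfer of $1$ from the trivial subgroup of $C_p$, and the module is generated by a Thom class. Every $H_\infty$-map $MU\to X$ satisfies the criterion.

\begin{theorem}[Senger {\cite[\S1.2 and Theorem 3.1]{Sen22}}]\label{thm:senger}
Let $X$ be a $p$-local $E_\infty$-ring.
\begin{enumerate}
\item Suppose $X$ is Landweber exact of height at most $2$, with even homotopy. Then a complex orientation satisfying the Ando criterion lifts uniquely to $\pi_0\Or(X)$.
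\item Suppose $X$ is $L_2$-local and complex orientable, and that $K(1)_*X$ and $K(1)_*L_{K(2)}X$ are even. Then a complex orientation has at most one lift to $\pi_0\Or(X)$.
\end{enumerate}
\end{theorem}

\subsection{$K(1)$-local rings}

Let $K$ be $p$-adic $K$-theory, with Bott class $v$. Let $L=K^{h\mu_{p-1}}$, so that $\pi_*L=\Z_p[v_1^{\pm1}]$ with $v_1=v^{p-1}$. Write $K^\vee_*X=\pi_*L_{K(1)}(K\wedge X)$. Fix a topological generator $c$ of $\Z_p^\times$ and let $\gamma$ be its Adams operation, so $\gamma v=cv$. Every $K(1)$-local spectrum sits in a fiber sequence
\begin{equation}\label{eq:fib}
X\longrightarrow L_{K(1)}(K\wedge X)\xrightarrow{\ \gamma-1\ }L_{K(1)}(K\wedge X).
\end{equation}

We use the following facts from \cite{Hop} and \cite[Chapter IX]{BMMS}. If $X$ is a $K(1)$-local $E_\infty$-ring, then $X^0$ of a space is a $\theta$-algebra, with Frobenius lift $\psi(f)=f^p+p\theta(f)$. Evaluating on spheres gives $\psi$ on $\pi_{2k}X$ for $k\ge0$. The ring $K^\vee_0X$ is a $\theta$-algebra on which $\gamma$ acts, and $\psi(v)=pv$. Finally, suppose $K^\vee_*J$ is even and finite free. Then the free $E_\infty$-ring on $J$ has even $K^\vee_*$, and its $K^\vee_0$ is the free $\theta$-algebra on $K^\vee_0J$.

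Our $\theta$-algebras are $p$-complete. We write $D\{\xi\}$ for the free $\theta$-algebra over $D$ on $\xi$. Modulo $p$ it is polynomial over $D/p$ on the $\theta^i\xi$.

\begin{definition}
A \emph{good ring} is a $K(1)$-local $E_\infty$-ring whose homotopy is even and torsion-free.
\end{definition}

Let $X$ be good. It is complex orientable, so Landweber exactness of $K$ shows that $K^\vee_*X$ is even and torsion-free. By \eqref{eq:fib}, $\pi_{2k}X$ is the group of $\gamma$-invariants in $(K^\vee_0X)v^k$. On this group
\[
\psi=p^k\bar\psi,\qquad\text{where }\bar\psi(fv^k)=\psi(f)v^k.
\]
In particular $1-\frac1p\psi$ is bijective on $\pi_{2k}X$ for $k\ge2$.

\begin{lemma}\label{lem:realize}
Let $X$ be good, and let $J$ be a spectrum with $K^\vee_*J$ even and pro-free. Every $\gamma$-equivariant homomorphism $K^\vee_0J\to K^\vee_0X$ is induced by a map $J\to X$.
\end{lemma}

\begin{proof}
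By pro-freeness, $[J,L_{K(1)}(K\wedge X)]=\mathrm{Hom}(K^\vee_0J,K^\vee_0X)$, with $\gamma$ acting by conjugation. Fixed elements lift along \eqref{eq:fib}.
\end{proof}

The \emph{Hasse invariant} of a complex orientable ring is the coefficient of $x^p$ in its $p$-series modulo $p$. It is independent of the orientation. For $K$ it is $v^{p-1}$.

\subsection{Logarithms}

For an $E_\infty$-ring $X$ and $n\ge1$, the Bousfield--Kuhn functor gives a natural $K(n)$-equivalence
\[
\log_n\colon gl_1X\longrightarrow L_{K(n)}X.
\]
Rezk \cite[Theorem 1.9]{Rez06} showed that, for $X$ $K(1)$-local, $\log_1$ acts on $\pi_{2k}$ by $1-\frac1p\psi$ when $k\ge1$. The next lemma is the part of the argument of \cite{AHR} and \cite[\S2.5]{Wil} that we need.

\begin{lemma}\label{lem:transfer}
Let $X$ and $X'$ be good rings, with $\pi_*X'$ concentrated in weights divisible by $p-1$. Let $\epsilon\colon X\to X'$ be a map of spectra with $\epsilon(1)=1$. For each $\alpha\in\Or(X)$ there is $\alpha'\in\Or(X')$ with
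\[
(1-\tfrac1p\psi)\,g_k(\alpha')=\epsilon\big((1-\tfrac1p\psi)\,g_k(\alpha)\big)\qquad(k\ge1).
\]
\end{lemma}

\begin{proof}
Consider the composite $\epsilon\log_1\alpha\colon Q\to X'$. By naturality of $\log_1$, its restriction to $gl_1S$ is
\[
gl_1S\xrightarrow{\log_1}L_{K(1)}S\longrightarrow X\xrightarrow{\ \epsilon\ }X'.
\]
As $\epsilon(1)=1$, this is homotopic to $gl_1S\to gl_1X'\xrightarrow{\log_1}X'$. So we obtain a nullhomotopy of $\Sigma^{-1}bu\to gl_1X'\to X'$.

Since $p-1\ge2$, the map $\log_1\colon gl_1X'\to X'$ is an isomorphism on homotopy in positive degrees. The spectrum $\Sigma^{-1}bu$ has homotopy only in positive degrees, so the nullhomotopy lifts to $gl_1X'$. This gives $\alpha'$ with $\log_1\alpha'\simeq\epsilon\log_1\alpha$. Now evaluate on $\pi_{2k}$.
\end{proof}

\begin{corollary}\label{cor:todd}
There is an element of $\Or(L)$ with $g_k=-\frac{B_k}{k}v^k$ when $(p-1)\mid k$, and $g_k=0$ otherwise.
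\end{corollary}

\begin{proof}
Apply the lemma to the Todd orientation of $K$ and the map $K\to L$ which averages over $\mu_{p-1}$.
\end{proof}

\section{The $K(2)$-local Case}

Fix $\lambda\in1+p\Z_p$. Let $N=\Q_p[a,b]$, with $a$ and $b$ of weight $p-1$, and let $M=\Q_p[v_1,v_2]$ be the subring generated by
\[
v_1=\lambda a+b,\qquad v_2=a^pb/p^p.
\]
Since $a^p(v_1-\lambda a)=p^pv_2$, the ring $N$ is free over $M$ on $1,a,\dots,a^p$. Define an automorphism $\sigma$ of $N$ and an operator $T$ on $M$ by
\[
\sigma(a)=b,\qquad\sigma(b)=p^{p-1}a,\qquad Tf=\tfrac1p\Tr_{N/M}(\sigma f).
\]
This section shows that these formulae compute power operations in Morava $E$-theory. The notation in the statement is explained in \S2.1.

\begin{theorem}\label{thm:K2}
There are classes $v_1,v_2\in\pi_*\hE$ with the following properties.
\begin{enumerate}
\item $\pi_*\hE$ is the degreewise $v_1$-adic completion of $\Z_p[v_1,v_2^{\pm1}]$, and $v_1$ lifts the Hasse invariant.
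\item There is an isomorphism of $\pi_*E[1/p]$-algebras
\[
N\otimes_M\pi_*E[1/p]\cong A_1\otimes_{A_0}\pi_*E[1/p]
\]
under which $\sigma(f)$ corresponds to $P(f)$ for $f\in M$.
\end{enumerate}
\end{theorem}

\subsection{Deformations of Frobenius}

Let $\Gamma$ be the Honda formal group of height two over $\F_p$. Its endomorphism $F(x)=x^p$ satisfies $F^2=[p]$. Let $E$ be the associated Morava $E$-theory and $A_0=\pi_0E$. The group $\pi_2E$ is the module of invariant differentials on the universal deformation. Let $A_1$ be the quotient of $E^0B\Sigma_p$ by the transfer ideal.

We recall the description of power operations in \cite{Str,AHS,Rez09}. The ring $A_1$ is complete local and classifies isogenies $\phi$ between deformations of $\Gamma$ which lift $F$. The source and target of $\phi$ are classified by maps $s,t\colon A_0\to A_1$, and $A_1$ is free of rank $p+1$ over $A_0$ via $s$. The total power operation is a ring map
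\[
P\colon\bigoplus_{k\ge0}\pi_{2k}E\longrightarrow\bigoplus_{k\ge0}A_1\otimes_{A_0}\pi_{2k}E.
\]
It is $t$ in weight $0$, and it is pullback of differentials along $\phi$ in weight $1$.

There is a unique isogeny $\widehat\phi$ with $\widehat\phi\phi=[p]$, and it lifts $F$ because $F^2=[p]$. It is classified by an involution $w$ of $A_1$ with $ws=t$. Given a generator $\beta\in\pi_2E$, define $d,d'\in A_1$ by
\[
P(\beta)=d\beta,\qquad d'=w(d).
\]

\begin{lemma}\label{lem:A1}
We have $A_1=\Z_p[[d,d']]/(dd'-p)$. The map $s$ induces an isomorphism $A_0/p\to A_1/d$. Modulo $d$, we have $t(f)\equiv s(f)^p$, and $d'\beta^{p-1}$ is the Hasse invariant.
\end{lemma}

\begin{proof}
Differentiating $\widehat\phi\phi=[p]$ gives $dd'=p$. Where $d=0$ we therefore have $p=0$, and $\phi$ has zero derivative. So it factors through the relative Frobenius, and by degree it is the relative Frobenius up to isomorphism. Conversely the relative Frobenius has zero derivative. This identifies $A_1/d$ with $A_0/p$ and $t$ with the $p$th power map.

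On this locus $\widehat\phi$ is the Verschiebung. Its derivative $d'$ is the Hasse invariant, which generates the maximal ideal of $A_0/p$. So $d$ and $d'$ generate the maximal ideal of $A_1$. Then $A_1$ is a two-dimensional quotient of the two-dimensional domain $\Z_p[[d,d']]/(dd'-p)$, and the two are equal.
\end{proof}

Let $\m=(d,d')$. The associated graded ring of $A_1$ is $\F_p[d,d']$.

Over $\F_{p^2}$, each $\zeta\in\mu_{p^2-1}$ acts on $\Gamma$ by $x\mapsto\zeta x$, and $F\zeta=\zeta^pF$. Put
\[
\hE=E(\F_{p^2},\Gamma)^{h(\mu_{p^2-1}\rtimes\mathrm{Gal}(\F_{p^2}/\F_p))}.
\]
The group has order prime to $p$, so the $E_\infty$-map $\hE\to E$ has a retraction of $\hE$-modules.

The element $\zeta$ acts on deformations of Frobenius, by $\zeta$ on the source and by $\zeta^p$ on the target. The eigenspaces of $\mu_{p^2-1}$ are Galois stable, so they define $\Z/(p^2-1)$-gradings on $\pi_*E$ and $A_1$. We call this grading the \emph{character}, and normalize it so that $\pi_2E$ has a generator of character $1$. Then $\pi_*\hE$ is the part of $\pi_*E$ of character $0$. The map $s$ preserves characters, while $t$ and $w$ multiply them by $p$. If $\beta$ has character $1$, then $d$ has character $p-1$ and $d'$ has character $1-p$.

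\subsection{A normal form}

\begin{proposition}\label{prop:normal}
There are a generator $\beta\in\pi_2E$ of character $1$ and an element $u\in A_0$ of character $1-p$ such that $A_0=\Z_p[[u]]$ and
\[
s(u)=\lambda d'+d^p.
\]
\end{proposition}

\begin{proof}
Start with any generator $\beta$ of character $1$. By Lemma \ref{lem:A1} there is $u$ of character $1-p$ with $s(u)\equiv d'$ modulo $d$, and then $A_0=\Z_p[[u]]$. The error
\[
e=\lambda d'+d^p-s(u)
\]
has character $1-p$ and is divisible by $d$. The quotient $e/d$ has the nonzero character $2(1-p)$, so it lies in $\m$. Thus $e\in\m^2$, and $s(u)\equiv d'$ and $t(u)\equiv d$ modulo $\m^2$.

Suppose $e\in\m^n$ with $n\ge2$. We will modify $u$ and $\beta$ so that $e\in\m^{n+1}$. The leading form of $e$ is a sum of terms $e_{ij}d^i(d')^j$ with $e_{ij}\in\Z$, $i+j=n$ and $j-i\equiv1$ modulo $p+1$. In particular $i\ne j$. There are three cases.

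\emph{The term $d^n$ does not occur.} Modulo $d'$ we have $p\equiv0$ and $\lambda\equiv1$. Applying $w$ to Lemma \ref{lem:A1} also gives $s(u)\equiv t(u)^p$. Therefore
\[
e\equiv(d-t(u))^p\equiv w(e)^p\pmod{d'}.
\]
Since $w(e)\in\m^n$, this gives $e\in(d')+\m^{pn}$.

\emph{Terms with $j>i$.} Here $d^i(d')^j\equiv s(p^iu^{j-i})$ modulo $\m^{n+1}$. We remove the term by adding $e_{ij}p^iu^{j-i}$ to $u$. This element has character $1-p$.

\emph{Terms with $i>j\ge1$.} Put $r=i-j$, so that $d^i(d')^j=p^jd^r$ and $p+1$ divides $r+1$. Replace $\beta$ by $h\beta$, where
\[
h=1+e_{ij}p^{j-1}u^{r+1}
\]
has character $0$. This multiplies $d'$ by $s(h)/t(h)$ and $d$ by its inverse. Both $s(h)$ and $t(h)$ lie in $1+\m^{n-1}$, and
\[
s(h)/t(h)\equiv1+e_{ij}p^{j-1}\big((d')^{r+1}-d^{r+1}\big)\pmod{\m^n}.
\]
So modulo $\m^{n+1}$ the element $d^p$ is unchanged, while $\lambda d'$ changes by
\[
e_{ij}p^{j-1}(d')^{r+2}-e_{ij}p^jd^r.
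\]
The second summand cancels our term. The first falls under the previous case.

These steps do not change $d$, $d'$ or $s(u)$ modulo $\m^2$, so we may treat the terms one at a time. The corrections tend to zero in the $(p,u)$-adic topology as $n$ grows, and we pass to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K2}]
Put $v_1=u\beta^{p-1}$ and $v_2=\beta^{p^2-1}$. The monomials $u^i\beta^k$ of character $0$ are exactly the $v_1^iv_2^j$ with $j\in\Z$. Together with Lemma \ref{lem:A1}, this gives (1).

For (2), put $a=d'\beta^{p-1}$ and $b=d^p\beta^{p-1}$. Then $\lambda a+b=v_1$ and $a^pb=p^pv_2$, so we have a map from the left side of (2) to the right. The element $d$ generates $A_1$ over $A_0$, by Nakayama's lemma and the formula for $s(u)$. The relation $(d')^p(u-\lambda d')=p^p$ shows that $d=p/d'$ lies in $A_0[1/p][d']$. Hence our map is a surjection of free modules of rank $p+1$, and so an isomorphism. Finally,
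\begin{align*}
P(v_1)&=(\lambda d+(d')^p)\,d^{p-1}\beta^{p-1}=\lambda b+p^{p-1}a=\sigma(v_1),\\
P(v_2)&=d^{p^2-1}v_2=ab^p/p=\sigma(v_2).\qedhere
\end{align*}
\end{proof}

\subsection{The Hecke condition}

By Theorem \ref{thm:K2}, the operator $\frac1p\Tr_{A_1/A_0}\circ P$ on $\pi_{2k}E[1/p]$ extends $T$. We give it the same name. The following argument is that of \cite{AHR}.

\begin{proposition}\label{prop:hecke}
For $\alpha\in\Or(E)$ and $k\ge1$ we have $(1-T+p^{k-1})g_k(\alpha)=0$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.11]{Rez06}, $\log_2$ acts on $\pi_{2k}E$ by $1-T+\frac1p\Psi$. Here $\Psi$ is the operation attached to the quotient by the full $p$-torsion subgroup. For our $\Gamma$ that quotient is $\widehat\phi\phi=[p]$, so $\Psi=p^k$.

Since $bu$ is $K(2)$-acyclic, $L_{K(2)}Q\simeq L_{K(2)}gl_1S\simeq L_{K(2)}S$. By naturality, $\log_2\alpha\colon Q\to E$ factors through the unit $L_{K(2)}S\to E$. The unit is zero on $\pi_{2k}$: its image is fixed by $1+p\in\mathrm{Aut}(\Gamma)$, which acts on the torsion-free group $\pi_{2k}E$ by a scalar other than $1$.
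\end{proof}

\section{The $K(1)$-local Case}

Put $Z=L_{K(1)}\hE$ and $y=v_2/v_1^{p+1}$. The homotopy of $Z$ is obtained from that of $\hE$ by inverting $v_1$ and completing at $p$, so
\[
\pi_*Z=B[v_1^{\pm1}],\qquad B=\Z_p((y^{-1}))^\wedge_p.
\]
Let $C=\Z_p[y]^\wedge_p\subset B$. Our aim is the following theorem. By a \emph{$\Z_p$-torsor} over a ring we mean the union of a tower of $\Z/p^n$-Galois extensions.

\begin{theorem}\label{thm:K1}
There is a good ring $Y$ with $\pi_*Y=C[v_1^{\pm1}]$, and an $E_\infty$-map $Y\to Z$ inducing the inclusion. If $V=K^\vee_0Y$, then $V/p$ is a $\Z_p$-torsor over $\F_p[y]$, with generator acting by $\gamma$. When $\lambda=1$ there is also an $E_\infty$-map $\ev\colon Y\to L$ with $y\mapsto0$ and $v_1\mapsto v_1$.
\end{theorem}

\subsection{Frobenius on the ordinary locus}

We first check that $\psi$ preserves $C$. This is the criterion of \cite{LN}.

\begin{lemma}\label{lem:psi}
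There is a map of $M$-algebras $\kappa\colon N\to C[v_1^{\pm1}][1/p]$ with $\psi=\kappa\sigma$ on $M$. Moreover
\begin{equation}\label{eq:psi}
\psi(y)=\eta\,y^p,\qquad\psi(v_1)=p^{p-1}\rho\,v_1,
\end{equation}
where $\eta,\rho\in1+pC$ satisfy $\eta\equiv1-py\pmod{p^2}$ and $\rho(0)=\lambda^{-1}$.
\end{lemma}

\begin{proof}
We may compute in $L_{K(1)}E$, of which $Z$ is a retract. For a $K(1)$-local ring the analogue of $A_1$ is $\pi_0$, and the total power operation is $\psi$ \cite[\S2.4]{LN}. So naturality gives an $A_0$-algebra map $\kappa\colon A_1\to\pi_0L_{K(1)}E$ with $\psi=\kappa P$. In the cohomology of $S^2$ we have $\beta^p=0$, so $\psi(\beta)=p\theta(\beta)$ and $p$ divides $\kappa(d)$.

Put $q=\kappa(b)/v_1$. Then $p$ divides $q$, and
\[
\kappa(a)=\lambda^{-1}(1-q)v_1,\qquad q(1-q)^p=\lambda^pp^py.
\]
By Hensel's lemma this equation has only one solution divisible by $p$, and that solution lies in $p^pyC$. This gives the map $\kappa$ of the statement. Applying it to $\sigma(v_1)=\lambda b+p^{p-1}a$ and $\sigma(v_2)=ab^p/p$ yields \eqref{eq:psi} with
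\[
\rho=\lambda^{-1}(1-q)+\lambda^{p+1}py(1-q)^{-p},\qquad
\eta=\lambda^{p^2-1}(1-q)^{1-p^2}\rho^{-p-1}.
\]
Modulo $p^2$ we have $q\equiv0$ and $\lambda^p\equiv1$. Hence $\rho\equiv\lambda^{-1}(1+py)$ and $\eta\equiv1-py$.
\end{proof}

\subsection{Artin--Schreier--Witt torsors}

\begin{lemma}\label{lem:ASW}
Let $D$ be a torsion-free $\theta$-algebra and $f\in D$. The map $D\{r\}\to D\{\xi\}$ given by $r\mapsto\psi\xi-\xi-f$ is a $\Z_p$-torsor modulo $p$. The generator acts by $\xi\mapsto\xi+1$.
\end{lemma}

\begin{proof}
The Witt vector functor is right adjoint to forgetting $\theta$ \cite{Joy}. So $\mathrm{Spec}(D\{\xi\}/p)$ is the scheme $W$ of Witt vectors over $D/p$, and $\psi$ is its Frobenius $F$. Our map is $F-1-f\colon W\to W$. On Witt vectors of length $n$ this is a translate of the Lang isogeny, which is Galois with group $W_n(\F_p)=\Z/p^n$.
\end{proof}

On a $\Z_p$-torsor in characteristic $p$ with generator $\gamma$, the operator $\gamma-1$ is locally nilpotent, since $(\gamma-1)^{p^n}=\gamma^{p^n}-1$. Its kernel is the base ring. It is surjective, since its cokernel is the colimit of the first cohomology groups of the finite Galois layers, and these vanish.

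\subsection{Attaching cells}

The element $\log c^{1-p}$ is $p$ times a unit. Put
\[
f=\frac{\log\rho}{\log c^{1-p}}\in C.
\]

\begin{proof}[Proof of Theorem \ref{thm:K1}]
We work $K(1)$-locally, and write $S$ for the local sphere. Let $J$ be the pullback of $\gamma-1\colon K\to K$ along the unit $S\to K$. It sits in a cofiber sequence $S\to J\to S$. Inside the ring $K^\vee_0K$ of continuous functions on $\Z_p^\times$, the group $K^\vee_0J$ consists of the functions which change by a constant under translation by $c$. So it has a basis $1,\xi$ with $\gamma\xi=\xi+1$.

Let $Y_0$ be the free $E_\infty$-ring on $J\vee S$, with the bottom cell of $J$ identified with the unit. Calling the second generator $y$, we have $K^\vee_0Y_0=\Z_p\{\xi,y\}$. The elements
\[
r_1=\psi\xi-\xi-f(y),\qquad r_2=\theta y-\tfrac1p(\eta(y)-1)y^p
\]
are $\gamma$-invariant, so they lift to $\pi_0Y_0$ by \eqref{eq:fib}. Define $Y$ by attaching two $E_\infty$-cells to kill these lifts.

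\emph{The $K$-homology of $Y$.} By induction on $i$, the difference $\theta^ir_2-\theta^{i+1}y$ lies in $\Z_p[y,\dots,\theta^iy]^\wedge_p$. So $\Z_p\{y\}/p$ is polynomial on $y$ over $\Z_p\{r_2\}/p$, and killing the $\theta^ir_2$ in $\Z_p\{y\}$ gives the $\theta$-algebra $C$. By Lemma \ref{lem:ASW} with $D=\Z_p\{y\}$, the map
\[
\Z_p\{r_1,r_2\}\longrightarrow\Z_p\{\xi,y\}
\]
is therefore flat modulo $p$. The K\"unneth spectral sequence for $\pi_*(K\wedge Y/p)$ is thus concentrated on its zero line. We conclude that $K^\vee_*Y$ is even and torsion-free, and that $V/p$ is the base change to $\F_p[y]$ of the torsor in Lemma \ref{lem:ASW}. By completeness, $\gamma-1$ is surjective and topologically nilpotent on $V$, with kernel $C$.

\emph{The homotopy of $Y$.} If $p-1$ does not divide $k$, then $c^k\gamma-1$ is invertible on $V$, so $\gamma-1$ is invertible on $Vv^k$. Put
\[
\nu=\exp(\xi\log c^{1-p})\in1+pV,\qquad v_1=\nu v^{p-1}.
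\]
Then $v_1$ is a $\gamma$-invariant unit, and \eqref{eq:fib} gives $\pi_*Y=C[v_1^{\pm1}]$.

\emph{Maps out of $Y$.} Let $X$ be a good ring with classes $y$ and $v_1$ satisfying \eqref{eq:psi}, where $v_1$ lifts the Hasse invariant. Then $\nu_X=v_1/v^{p-1}\in K^\vee_0X$ is congruent to $1$ modulo $p$. It satisfies $\gamma\nu_X=c^{1-p}\nu_X$ and $\psi\nu_X=\rho\nu_X$. So $\xi_X=\log\nu_X/\log c^{1-p}$ satisfies
\[
\gamma\xi_X=\xi_X+1,\qquad\psi\xi_X=\xi_X+f(y).
\]
By Lemma \ref{lem:realize} there is a map $J\to X$ with $1\mapsto1$ and $\xi\mapsto\xi_X$. Together with $y$, it gives an $E_\infty$-map $Y_0\to X$. The lifts of $r_1$ and $r_2$ map to zero, because $\pi_0X$ injects into $K^\vee_0X$. We obtain $Y\to X$, and it preserves $y$ and $v_1$.

This applies to $X=Z$ by Lemma \ref{lem:psi}. When $\lambda=1$ we have $\rho(0)=1$, so it also applies to $X=L$ with $y=0$.
\end{proof}

\subsection{The rings $R_\lambda$}

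Define $E_\infty$-rings
\[
\tR=Y\times_Z\hE,\qquad\hR=\tau_{\ge0}\tR.
\]
In weight $(p-1)m$ with $m\ge0$, the subgroups of $Bv_1^m$ coming from $Y$ and $\hE$ are
\[
Cv_1^m\qquad\text{and}\qquad y^{\lfloor m/(p+1)\rfloor}\Z_p[[y^{-1}]]\,v_1^m.
\]
Their sum is everything, and their intersection is spanned by the monomials in $v_1$ and $v_2$. So $\pi_*\hR=\Z_p[v_1,v_2]$.

Let $H\Q[v_1,v_2]$ be the free rational $E_\infty$-ring on two classes of these weights, and put
\[
R_\lambda=\hR\times_{\hR_\Q}H\Q[v_1,v_2].
\]
Then $\pi_*R_\lambda=\Z_{(p)}[v_1,v_2]$, and $\hR$ is the $p$-completion of $R_\lambda$. The ring $R_\lambda$ is even, hence complex orientable.

In $\pi_*E$ the first Hazewinkel generator is nonzero modulo $p$, and the second is a unit while $v_1$ is not. For degree reasons the first is then a unit multiple of $v_1$ in $\pi_*R_\lambda$, and the second is a unit multiple of $v_2$ modulo $v_1^{p+1}$. So $R_\lambda$ is a form of $\BP{2}$.

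The ring $\ell$ is obtained in the same way from $\tau_{\ge0}L$ and $H\Q[v_1]$. For $\lambda=1$, the map $\ev\colon Y\to L$ and the freeness of $H\Q[v_1,v_2]$ give $\ev\colon R_1\to\ell$.

\section{The Atkin Operator and the Eisenstein Measure}

Proposition \ref{prop:hecke} tells us to look for elements in the kernel of $1-T+p^{k-1}$. Lemma \ref{lem:transfer} tells us that they should be interpolated by a map of spectra. This section does both. We write $M_k$ for the part of $M$ of weight $k$.

\begin{theorem}\label{thm:eis}
Let $k=(p-1)m$ range over the positive multiples of $p-1$.
\begin{enumerate}
\item If $\lambda\ne1$, then $1-T+p^{k-1}$ is injective on $M_k$.
\item If $\lambda=1$, its kernel is a line. This line contains a unique $E_k$ congruent to $v_1^m$ modulo $v_2$, and $E_k\in\Q[v_1,v_2]$.
\item If $\lambda=1$, there is a map of spectra $\Eis\colon L\to Y$ with $\Eis(1)=1$ and, for all $k$,
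\[
\Eis\big((1-\tfrac1p\psi)v_1^m\big)=(1-\tfrac1p\psi)E_k.
\]
\end{enumerate}
\end{theorem}

\subsection{The Atkin operator}

The ring $C$ is free over $\psi(C)$ on $1,y,\dots,y^{p-1}$, as one checks modulo $p$. Since $V/p$ is ind-\'etale over $\F_p[y]$, the same elements are a basis for $V$ over $\psi(V)$. So $\psi$ has a trace $\Tr_\psi\colon V\to V$. It commutes with $\gamma$, preserves $C$, and satisfies $\Tr_\psi(\psi(h)h')=h\Tr_\psi(h')$.

Lemma \ref{lem:psi} gives
\[
y^p\equiv\psi(y)+p\,\psi(y)\,y\pmod{p^2}.
\]
Reading off the diagonal entries of multiplication by $y^i$, we find modulo $p^2$ that
\begin{equation}\label{eq:trace}
\Tr_\psi(1)=p,\qquad\Tr_\psi(y^i)\equiv0\quad(0<i<p-1),\qquad\Tr_\psi(y^{p-1})\equiv-py.
\end{equation}
In particular the trace is divisible by $p$.

\begin{definition}
The \emph{Atkin operator} on $V$ is $U=\frac1p\Tr_\psi$. We extend it to $\pi_*Y\subset V[v^{\pm1}]$ by $U(hv^k)=U(h)v^k$.
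\end{definition}

Thus $U\psi=1$ on $V$, and $U\psi=p^k$ on $\pi_{2k}Y$.

\begin{proposition}\label{prop:nilp}
The operator $U$ preserves $yV$, and $1-U$ is bijective on $yV$.
\end{proposition}

\begin{proof}
The ideal $yV$ is spanned over $\psi(V)$ by $y,\dots,y^p$. The constant term of $\Tr_\psi(y^i)$ is the trace of $y^i$ on $C/\psi(y)C=\Z_p[y]/y^p$, which is zero for $i>0$. So $U(yV)\subset yV$.

By \eqref{eq:trace}, modulo $p$ we have
\[
U(y^n)\equiv\begin{cases}y^{n/p}&\text{if }p\mid n,\\-y^{(n+1)/p}&\text{if }p\mid n+1,\\0&\text{otherwise.}\end{cases}
\]
Since $p\ge3$, this lowers the degree whenever $n\ge1$. So $U$ is locally nilpotent on $y\F_p[y]$.

Now $V/p$ is flat over $\F_p[y]$, so $y\F_p[y]$ is the kernel of $\gamma-1$ on $y(V/p)$. Suppose $h\in y(V/p)$ is killed by $(\gamma-1)^j$. By induction on $j$, some $U^n$ kills $(\gamma-1)h$. Then $U^nh\in y\F_p[y]$, and a further power of $U$ kills it. Thus $U$ is locally nilpotent on $y(V/p)$. The module $yV\cong V$ is $p$-complete, so $\sum_nU^n$ converges pointwise on it and inverts $1-U$.
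\end{proof}

The next statement replaces the Eichler--Shimura relation.

\begin{proposition}\label{prop:ES}
On $M_k\subset\pi_{2k}Y[1/p]$ we have $T=U+\frac1p\psi$. Hence
\[
1-T+p^{k-1}=(1-U)(1-\tfrac1p\psi).
\]
\end{proposition}

\begin{proof}
The domain $\pi_*Y$ is free on $1,y,\dots,y^{p-1}$ over the image of $\bar\psi$, and the corresponding trace is $pU$. Let $\mathcal F$ be its field of fractions. Write $\mathcal F'$ for $\mathcal F$ regarded as an extension of itself via $\bar\psi$. This extension has degree $p$ and is generated by $y$.

Let $\bar\sigma$ be the automorphism of $N$ which is $p^{-k}\sigma$ in weight $k$. Then $\bar\sigma\sigma=1$, and $\kappa\bar\sigma=\bar\psi$ on $M$ by Lemma \ref{lem:psi}. So we have maps of $\mathcal F$-algebras
\[
\kappa\colon N\otimes_M\mathcal F\to\mathcal F,\qquad\kappa\bar\sigma\colon N\otimes_M\mathcal F\to\mathcal F'.
\]
The image of the second is a field containing $\kappa(N)\supset M$. So it contains $y$ and is all of $\mathcal F'$. The source has dimension $p+1$ and has quotient fields of degrees $1$ and $p$. It is therefore their product. For $h\in M_k$ we get
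\[
\Tr_{N/M}(\sigma h)=\kappa(\sigma h)+pU(\kappa\bar\sigma\sigma h)=\psi h+pUh.
\]
The second formula follows from $U\psi=p^k$.
\end{proof}

\subsection{Eisenstein series}

\begin{proof}[Proof of Theorem \ref{thm:eis}(1) and (2)]
We first compute $T$ modulo $v_2$. The fiber of $N$ over $v_2=0$ consists of the point $(a,b)=(0,v_1)$ with multiplicity $p$ and the point $(\lambda^{-1}v_1,0)$ with multiplicity one. The function $\sigma(v_2)$ vanishes at both. The function $\sigma(v_1)$ takes the values $\lambda v_1$ and $p^{p-1}\lambda^{-1}v_1$. So $T$ preserves the subspace $M_k^0=M_k\cap v_2M$, and acts on the line $M_k/M_k^0$ by $\lambda^m+p^{k-1}\lambda^{-m}$. Thus $1-T+p^{k-1}$ acts on this line by
\[
(1-\lambda^m)(1-p^{k-1}\lambda^{-m}).
\]
The group $1+p\Z_p$ is torsion-free, so this scalar vanishes exactly when $\lambda=1$.

The subspace $M_k^0$ lies in $y\,\pi_{2k}Y[1/p]$. The operator $1-\frac1p\psi$ preserves the latter and is injective on it. So is $1-U$, by Proposition \ref{prop:nilp}. By Proposition \ref{prop:ES}, $1-T+p^{k-1}$ is injective on $M_k^0$, and hence bijective since $M_k^0$ is finite-dimensional. This gives (1) and the existence and uniqueness of $E_k$. When $\lambda=1$ the operator $T$ is defined over $\Q$, and so is $E_k$.
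\end{proof}

\subsection{The Eisenstein measure}

Now let $\lambda=1$. The ring $K^\vee_0L$ consists of the continuous functions $\Z_p^\times/\mu_{p-1}\to\Z_p$, and $\psi$ acts on it as the identity. A homomorphism $K^\vee_0L\to V$ is thus a $V$-valued measure.

\begin{proof}[Proof of Theorem \ref{thm:eis}(3)]
The map $\ev$ induces $V/yV\to K^\vee_0L$. Modulo $p$ this is an equivariant map of $\Z_p$-torsors over $\F_p$, hence an isomorphism. Both sides are torsion-free and $p$-complete, so it is an isomorphism.

It follows that $h\equiv\psi h$ modulo $yV$ for all $h\in V$. Applying $U$ gives $Uh\equiv h$ modulo $yV$. By Proposition \ref{prop:nilp}, each coset of $yV$ then contains exactly one element fixed by $U$. In other words,
\[
\ev\colon V^{U=1}\longrightarrow K^\vee_0L
\]
is an isomorphism. Its inverse is a $\gamma$-equivariant measure with values in $V$, which sends $1$ to $1$. By Lemma \ref{lem:realize} it is induced by a map $\Eis\colon L\to Y$ with $\Eis(1)=1$.

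Both sides of the formula in (3) are fixed by $U$: the left by construction, and the right by Proposition \ref{prop:ES}. Both have image $(1-p^{k-1})v_1^m$ under $\ev$. So they are equal.
\end{proof}

\section{Assembling the Orientations}

We need two more lemmas. The first carries the Ando criterion from height one to height two.

\begin{lemma}\label{lem:ando}
A complex orientation of $\hE$ satisfies the Ando criterion if its image in $Z$ does.
\end{lemma}

\begin{proof}
The image in $L_{K(1)}E$ satisfies the criterion. So it suffices to show that the maps $\hE\to E\to L_{K(1)}E$ are injective on $(-)^*(BC_p\times\mathbb{CP}^\infty)/I$. The first has a retraction of $\hE$-modules.

For the second, the rings in question are power series rings in one variable, and it suffices to treat $(-)^0(BC_p)/I$. For $E$ this is
\[
D=A_0[[x]]\big/\big([p](x)/x\big).
\]
The series $[p](x)/x$ has constant term $p$, so $D$ is a regular local ring, hence a domain. It is finite over $A_0$ by Weierstrass preparation. The corresponding ring for $L_{K(1)}E$ is free of rank $p-1$ over $\pi_0L_{K(1)}E\supset A_0$. So the kernel is an ideal of $D$ meeting $A_0$ in zero. In a domain integral over $A_0$, such an ideal is zero.
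\end{proof}

\begin{lemma}\label{lem:rational}
Let $X$ be $R_\lambda$ or $\ell$. An element of $\pi_0\Or(X)$ is determined by its coefficients $g_k$. An element of $\pi_0\Or(X^\wedge_p)$ lifts to $\pi_0\Or(X)$ if its coefficients lie in $\pi_*X\otimes\Q$.
\end{lemma}

\begin{proof}
Apply $\Or$ to the arithmetic square of $X$. By \S1.1 the rational corners have $\pi_1=0$, and their components are sequences of coefficients. So we get a pullback of sets on $\pi_0$. This gives the second claim and reduces the first to $X^\wedge_p$.

Since $MU$ is connective, $\Or(\hR)=\Or(\tR)$ and $\Or(\ell^\wedge_p)=\Or(L)$. The rings $\tR$ and $L$ are $L_2$-local and complex orientable. We have $L_{K(1)}\tR=Y$ and $L_{K(2)}\tR=\hE$, and the rings $Y$, $\hE$ and $L$ are even and Landweber exact. So Theorem \ref{thm:senger}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\lambda=1$ and $R=R_1$. Let $\alpha\in\Or(\ell)$ have coefficients $b_kv_1^{k/(p-1)}$ with $b_k\in\Q$. The coefficients in weights not divisible by $p-1$ vanish, for all the rings considered below.

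\emph{Orienting $Y$.} Apply Lemma \ref{lem:transfer} to the image of $\alpha$ in $\Or(L)$ and the map $\Eis$. By Theorem \ref{thm:eis}(3) and the injectivity of $1-\frac1p\psi$, we obtain $\alpha_Y\in\Or(Y)$ with
\[
g_k(\alpha_Y)=b_kE_k.
\]

\emph{Lifting the underlying orientation.} Let $x$ be the complex orientation underlying $\alpha_Y$, and choose any complex orientation $x_0$ of $\hR$. Then $x=x_0+\sum_{i\ge1}a_ix_0^{i+1}$ with $a_i\in\pi_{2i}Y$. On the other hand, $z$ is a power series in $x_0$ over $M$, and by \eqref{eq:char} $x$ is a power series in $z$ over $M$. So
\[
a_i\in\pi_{2i}Y\cap M=\pi_{2i}\hR,
\]
and $x$ is a complex orientation of $\hR$.

\emph{Gluing.} The image of $x$ in $Z$ comes from $\alpha_Y$, so it satisfies the Ando criterion. By Lemma \ref{lem:ando} its image in $\hE$ does too. Both $\hE$ and $Z$ are even and Landweber exact of height at most two. By Theorem \ref{thm:senger}(1), $x$ lifts to $\Or(\hE)$, and this lift lies over the same component of $\Or(Z)$ as $\alpha_Y$. We obtain a point of
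\[
\Or(Y)\times_{\Or(Z)}\Or(\hE)=\Or(\tR)=\Or(\hR).
\]
Its coefficients $b_kE_k$ lie in $\Q[v_1,v_2]$. By Lemma \ref{lem:rational} it lifts to $\Or(R)$, and this lift maps to the component of $\alpha$ under $\ev$. So the map in (2) is surjective, with the stated effect on coefficients.

\emph{Injectivity.} Let $\alpha'\in\Or(R)$. By Proposition \ref{prop:hecke} and Theorem \ref{thm:eis}(2), each $g_k(\alpha')$ is a multiple of $E_k$. It is therefore determined by its image under $\ev$. By Lemma \ref{lem:rational}, so is the component of $\alpha'$. This proves (2).

Finally, the orientation of Corollary \ref{cor:todd} has rational coefficients, so it lifts to $\Or(\ell)$ by Lemma \ref{lem:rational}. Applying (2) to it gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $p=2$, use $tmf_1(3)_{(2)}$ \cite{LN,Sen22}. For $p$ odd, Theorem \ref{thm:main} gives $E_\infty$-maps $MU\to R\to\ell\to H\Z_{(p)}$. For $n\ge3$, the $p$-completion of $\BP{n}$ receives no $E_{2p+3}$-map from $MU$ \cite[Theorem 1.3]{Sen17}, and all forms have the same $p$-completion as spectra \cite{AL}.
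\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Let $\lambda\ne1$, and suppose given an $H_\infty$-map $MU\to\hR$. Its underlying orientation satisfies the Ando criterion and has coefficients $g_k\in M_k$. By Theorem \ref{thm:senger}(1) its image in $E$ lifts to $\Or(E)$. Proposition \ref{prop:hecke} gives $(1-T+p^{k-1})g_k=0$, so $g_k=0$ for all $k$ by Theorem \ref{thm:eis}(1). Then $x=z$, and the formal group of $E$ is additive. But it is a deformation of a group of height two.
\end{proof}

\appendix
\section{Formulae for Eisenstein series}

We record the first few $E_k$. Nothing above depends on this appendix. Take $\lambda=1$.

\begin{proposition}
We have $E_{(p-1)m}=v_1^m$ for $m\le p$, and
\[
E_{p^2-1}=v_1^{p+1}-\frac{(p+1)\,p^{p-1}\,(p^{p-1}-1)^{p+1}}{1+p^{p^2-2}-(p+1)p^{p-2}}\;v_2.
\]
\end{proposition}

\begin{proof}
For $m\le p$ the space $M_{(p-1)m}$ is a line. Newton's identities for $a^{p+1}-v_1a^p+p^pv_2=0$ give
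\[
\Tr(a^j)=v_1^j\quad(1\le j\le p),\qquad\Tr(a^{p+1})=v_1^{p+1}-(p+1)p^pv_2.
\]
Since $\sigma(v_1)=v_1+(p^{p-1}-1)a$ and $\sigma(v_2)=a(v_1-a)^p/p$, we find
\begin{align*}
T(v_2)&=(p+1)p^{p-2}\,v_2,\\
T(v_1^{p+1})&=(1+p^{p^2-2})\,v_1^{p+1}-(p+1)p^{p-1}(p^{p-1}-1)^{p+1}\,v_2.
\end{align*}
The formula follows on solving for the eigenvector.
\end{proof}

\begin{example}
Let $p=3$. The proposition, and the same calculation in weight $10$, give
\[
E_8=v_1^4-\frac{1152}{17}\,v_2,\qquad E_{10}=v_1^5-\frac{3456}{31}\,v_1v_2.
\]
Modulo $v_1^2$, the formal group law of Theorem \ref{thm:main}(1) has logarithm
\[
x-\frac{v_1}{24}\,x^3-\frac{v_2}{142800}\,x^9+\Big(\frac1{4296600}+\frac{11}{3427200}\Big)v_1v_2\,x^{11}+\cdots.
\]
This gives two numerical checks. The number $142800$ is divisible by $3$ exactly once, as it must be for a form of $\BP{2}$. The coefficient of $x^{11}$ must be $3$-integral, although both of its denominators are divisible by $9$. Indeed, the sum is $4023/(12600\cdot341\cdot272)$, and $4023=27\cdot149$.
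\end{example}

\end{document}
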